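# Sharp $L^p$ and $L^p\to L^q$ estimates for maximal functions associated with dilations of degenerate hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study maximal averages over dilates of hypersurfaces whose principal curvatures may all vanish at a point. For the dilations $(t^ax',t^bx_d)$ with $a\ne b$, we prove the analogue of the Stein–Iosevich–Sawyer conjecture for graphs in every dimension, together with its converse. The range of exponents $p>2$ is decided by Fourier decay in one direction. In $\mathbb R^3$ we find this range for all dilations $(t^{a_1}x_1,t^{a_2}x_2,t^{a_3}x_3)$ and all analytic surfaces, apart from planes and an explicit family of cylinders. For isotropic dilations of an arbitrary transversal analytic surface in $\mathbb R^3$, we also determine, up to the boundary, which $L^p\to L^q$ estimates hold in Schlag's triangle.

## 1 Introduction

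Let $S\subset\mathbb R^d$ be a smooth hypersurface and let $\sigma=\eta\,dS$, where $0\le\eta\in C_0^\infty(S)$. Let $A=\operatorname{diag}(a_1,\dots,a_d)$ with $a_j>0$, and put $\delta_t=t^A$. We consider
$$
\mathcal A_tf(x)=\int f(x-\delta_tz)\,d\sigma(z),\qquad
\mathcal Mf=\sup_{t>0}|\mathcal A_tf|,\qquad
\mathcal M_{\rm loc}f=\sup_{1\le t\le 2}|\mathcal A_tf|. \tag{1.1}
$$

For the sphere and isotropic dilations, Stein [St] and Bourgain [B] proved that $\mathcal M$ is bounded on $L^p$ exactly when $p>d/(d-1)$. Two conjectures from [IS2] have guided the work on degenerate hypersurfaces. The first, due to Stein when $\gamma=1/2$, says that $|\widehat\sigma(\xi)|\lesssim|\xi|^{-\gamma}$ with $\gamma\le1/2$ implies boundedness for $p>1/\gamma$. The second says that, for $p>2$, boundedness is equivalent to the integrability of $\operatorname{dist}(\cdot,\Pi)^{-1/p}$ for all hyperplanes $\Pi$ that miss the origin.

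Iosevich–Sawyer [IS2] treated convex hypersurfaces of finite line type, and Ikromov–Kempe–Müller [IKM] treated transversal surfaces in $\mathbb R^3$. Oh [Oh] proved the case $\gamma=1/2$. Extending a theorem of Zimmermann [Z], Lee–Lee–Oh–Oh [LLOO] showed that non-transversal points of analytic hypersurfaces impose no condition when $p>2$. Further classes are studied in [BLMW, IT]. For nonisotropic dilations, the results we know of assume curvature or a special form of the surface; see [G, SS, IS1, IS2, L].

The local operator can also improve integrability. For the circle, Schlag [Sch] proved $L^p\to L^q$ bounds in the triangle
$$
\frac1{2p}<\frac1q\le\frac1p,\qquad \frac1q>\frac3p-1; \tag{1.2}
$$
see also [SchS, Lee]. Li and Wang [LW] obtained (1.2) for classes of surfaces in $\mathbb R^3$ with one non-vanishing principal curvature, and they allowed nonisotropic dilations. Later work, such as [LWZ], covers some special surfaces with flat points.

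In this article we remove the curvature hypotheses. The $L^p$ results are stated in subsection 1.1 and the $L^p\to L^q$ results in subsection 1.2.

### 1.1 Main theorems for nonisotropic dilations

Our first theorem holds in every dimension.

**Theorem 1.1.** *Let $\delta_t(x',x_d)=(t^ax',t^bx_d)$ with $a\neq b$. Let $S$ be the graph of a smooth function $\Phi$ with $\Phi(0)\ne0$. Assume that $\Phi-\Phi(0)$ vanishes at $0$ to order $m$, where $2\le m<\infty$ and $b\ne ma$. If $\eta$ is supported sufficiently near $(0,\Phi(0))$ and $p_0\ge2$, the following are equivalent.*

*(a) $\mathcal M$ is bounded on $L^p(\mathbb R^d)$ for every $p>p_0$.*

*(b) For every $p>p_0$ we have $|\widehat\sigma(0,\lambda)|\lesssim|\lambda|^{-1/p}$.*

*(c) For every $p>p_0$ we have $\sigma(\{|x_d-v|\le r\})\lesssim r^{1/p}$, uniformly in $v\in\mathbb R$ and $r>0$.*

For analytic hypersurfaces we can treat general dilations and the critical exponent. We need three definitions.

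A hyperplane $\{\omega\cdot x=c\}$ is *drifting* if $c\ne0$ and $\omega$ is an eigenvector of $A$. These are the hyperplanes that $\delta_t$ moves parallel to themselves.

We call $S$ *exceptional* if an open piece of it lies in a hyperplane or in a cylinder
$$
l_2(x)-c_2=C\,|l_1(x)-c_1|^{\beta/\alpha},
$$
where $l_1,l_2$ are linear forms with $l_1\circ\delta_t=t^\alpha l_1$, $l_2\circ\delta_t=t^\beta l_2$ and $\alpha\ne\beta$.

Finally, let $\Pi$ be the tangent hyperplane at $x_0\in S$. If $\eta(x_0)>0$ and $\eta$ has small support, resolution of singularities [AGV] gives
$$
\sigma(\{\operatorname{dist}(\cdot,\Pi)\le r\})\approx r^{1/h}|\log r|^{j},\qquad r\to0, \tag{1.3}
$$
for some $h>0$ and $j\ge0$. For $d=3$, $h$ is the height used in [IKM].

**Theorem 1.2.** *Let $S$ be analytic and not exceptional, and let $2<p<\infty$. Suppose that $\eta(x_0)>0$ and that $\eta$ is supported sufficiently near $x_0$.*

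*(a) If $\Pi$ is not drifting, then $\mathcal M$ is bounded on $L^p(\mathbb R^d)$.*

*(b) Let $\Pi$ be drifting, with normal $\omega$. Assume either that $d=3$, or that $A\omega=b\omega$ and $A=aI$ on $\omega^\perp$ with $a\neq b$. Then $\mathcal M$ is bounded on $L^p(\mathbb R^d)$ if and only if $p>h$.*

A closed analytic surface is never exceptional, so a partition of unity gives the following.

**Corollary 1.3.** *Let $S\subset\mathbb R^3$ be a closed analytic surface and $\eta\equiv1$. For any $a_1,a_2,a_3>0$ and $2<p<\infty$, the operator $\mathcal M$ is bounded on $L^p$ if and only if $\operatorname{dist}(\cdot,\Pi)^{-1/p}\in L^1(S)$ for every drifting plane $\Pi$.*

**Remark 1.4.** For isotropic dilations, Theorem 1.2(a) is in [LLOO] and Theorem 1.2(b) is in [IKM]. The exceptional cylinders cannot be admitted in general. For example, take $x_2=1+x_1^2$ and $\delta_t=(t,t^2)$. The substitution $x_2\mapsto x_2+x_1^2$ turns $\mathcal M_{\rm loc}$ into a Kakeya maximal operator, which is unbounded for every finite $p$.

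### 1.2 Main theorem for $L^p\to L^q$ estimates in $\mathbb R^3$

Now let the dilations be isotropic. In suitable linear coordinates, an analytic surface that is not a plane has the local form
$$
S=x_0+\{(y,\phi(y))\},\qquad \phi(0)=0,\quad\nabla\phi(0)=0,\quad\phi\not\equiv0 .
$$
For independent linear forms $l_1,l_2$ on $\mathbb R^2$, put
$$
W=|\phi|^{-1/p}\,|l_1l_2|^{1/q-1/p}. \tag{1.4}
$$

**Theorem 1.5.** *Let $(p,q)$ satisfy (1.2).*

*(a) If $W$ is integrable near $0$ for all $l_1,l_2$, and $\eta$ is supported sufficiently near $x_0$, then $\mathcal M_{\rm loc}:L^p(\mathbb R^3)\to L^q(\mathbb R^3)$ is bounded.*

*(b) Conversely, suppose that $\mathcal M_{\rm loc}:L^p\to L^q$ is bounded, $\eta(x_0)>0$ and $0\notin\Pi$. Then $W^\kappa$ is integrable near $0$ for all $l_1,l_2$ and all $0<\kappa<1$.*

Hölder's inequality gives a sufficient condition in terms of the height.

**Corollary 1.6.** *The conclusion of Theorem 1.5(a) holds whenever (1.2) holds and $\frac1q>\frac{h+1}p-1$.*

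If one principal curvature is nonzero, then $h\le2$, and we recover [LW, Corollary 1.4] for analytic surfaces. In general the height does not determine the answer. Both $y_2^m$ and $(y_2-y_1^2)^m$ have height $m$. Corollary 1.6 is sharp for the first, while the second admits every pair in (1.2) with $p>m$.

We do not settle the isotropic conjectures for $d\ge4$; the constants in Theorem 1.1 blow up as $b\to a$. Nor do we treat $p\le2$ or pairs outside (1.2).

The proofs have three parts.

(i) When $a\ne b$, the dilations move a frequency within a fixed two-dimensional plane. Using the stationary set method of [BGZZ], we bound the mean of $|\widehat\sigma(\delta_t\xi)|^2$ in $t$ by a quantity that depends only on the distribution of $\Phi$. It is then enough to decompose $S$ by the values of $\Phi$.

(ii) In $\mathbb R^3$ we decompose along the roots of $\partial_2\phi\,\partial_2^2\phi$, in the manner of [PhS] and [IKM]. Local smoothing for plane curves, applied across each piece, gives a preliminary bound. Orthogonality and decoupling along the piece make it sharp.

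(iii) These estimates lose $\lambda^\epsilon$ at frequency $\lambda$. As in [Oh], the loss is removed by interpolation with a power gain at one large exponent. We prove such a gain for every non-exceptional analytic hypersurface.

Section 2 proves the sufficiency statements, assuming Theorem 2.5. That theorem is proved in Section 3, and the necessary conditions are in Section 4.

We write $X\lessapprox Y$ if $X\le C_\epsilon\lambda^{C\epsilon}Y$, where $\epsilon>0$ can be taken arbitrarily small. A term is *negligible* if it is $O(\lambda^{-N})$ for as large an $N$ as we need.

## 2 Proof of sufficiency in Theorems 1.1, 1.2 and 1.5

Let $P_\lambda$ be a smooth projection to $|\xi|\approx\lambda$, where $\lambda\geq 2$ is dyadic. Put $M_p(\lambda)=\|\mathcal M_{\rm loc}P_\lambda\|_{L^p\to L^p}$.

If $2\le p<\infty$ and $M_p(\lambda)\lesssim\lambda^{-c}$, then $\mathcal M$ is bounded on $L^p$. To see this, rescale each interval $2^k\le t\le2^{k+1}$. The low frequencies are controlled by the nonisotropic Hardy–Littlewood maximal function. For fixed $\lambda$, the sets $\{|\delta_{2^k}\xi|\approx\lambda\}$ have bounded overlap, so the other terms can be summed in $\ell^p$.

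Since $M_\infty(\lambda)\lesssim1$, interpolation gives boundedness for all $p>p_0\geq 2$ once we know that
$$
M_{p_0}(\lambda)\lessapprox1,\qquad M_{p_1}(\lambda)\lesssim\lambda^{-c}\quad\text{for some }p_1<\infty,\ c>0. \tag{2.1}
$$

We shall use the Sobolev inequality
$$
\sup_{[1,2]}|F|^q\lesssim R\int_1^2|F|^q+R^{1-q}\int_1^2|F'|^q,\qquad R\ge1. \tag{2.2}
$$
The operator $\lambda^{-1}\partial_t\mathcal A_tP_\lambda$ is a sum of operators like $\mathcal A_tP_\lambda$, with densities $z_j\eta$. Hence the supremum in $t$ costs a factor $\lambda^{1/q}$ over the $L^q(dx\,dt)$ norm. For multipliers $m_t$, (2.2) gives
$$
\Big\|\sup_{1\le t\le2}|m_t(D)f|\Big\|_2^2\lesssim\sup_\xi\int_1^2\big(R|m_t(\xi)|^2+R^{-1}|\partial_tm_t(\xi)|^2\big)\,dt\ \|f\|_2^2 . \tag{2.3}
$$

**Lemma 2.1** ([BGZZ]). *Let $\Omega$ be a bounded semialgebraic set and $\Psi$ a real polynomial. The function $v\mapsto|\{z\in\Omega:v\le\Psi(z)\le v+1\}|$ changes monotonicity $O(1)$ times, and*
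$$
\Big|\int_\Omega e^{i\Psi}\Big|\lesssim\sup_v|\{z\in\Omega:v\le\Psi(z)\le v+1\}|.
$$
*The constants depend only on the dimension, the degree and the complexity of $\Omega$.*

A bounded polynomial amplitude can be included in the integral by adding a variable.

**Lemma 2.2.** *Let $\delta_t=(t^ax',t^bx_d)$ with $a\ne b$, and let $S$ be the graph of a smooth function $\Phi$. If $p_0\ge2$ and $\sigma(\{|x_d-v|\le r\})\lesssim r^{1/p_0}$ for all $v,r$, then $M_{p_0}(\lambda)\lessapprox1$.*

*Proof.* By non-stationary phase we may assume $|\xi_d|\approx\lambda$. Cut the parameter domain into cubes of side $\lambda^{-\epsilon}$. It suffices to treat one cube $Q$. On $Q$, replace $\Phi$ and the density by Taylor polynomials $P$ and $\tilde\eta$ of degree $O(1/\epsilon)$, with negligible error. The measure is then the image, under $(y,y_0)\mapsto(y,P(y))$, of Lebesgue measure on
$$
\Omega=\{(y,y_0):y\in Q,\ 0\le y_0\le\tilde\eta(y)\}.
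$$
Moreover, $|\Omega\cap\{|P-v|\le r\}|\lesssim r^{1/p_0}$ for $r\ge1/\lambda$.

Let $\mu(v)=|\Omega\cap\{v\le P\le v+1/\lambda\}|$. By Lemma 2.1, $\mu$ is monotone on each component of the complement of a set $U$ of $O(1)$ points. Split $\Omega$ into $O(\log\lambda)$ sets
$$
\Omega_w=\Omega\cap\{\lambda^{-1}+\operatorname{dist}(P,U)\approx w\}.
$$
Then $|\Omega_w|\lesssim w^{1/p_0}$. If $\operatorname{dist}(v,U)\approx w\gg1/\lambda$, then $\mu\ge\mu(v)$ on an interval of length $\approx w$ ending at $v$. Integrating over this interval gives
$$
\mu(v)\lesssim\lambda^{-1}w^{1/p_0-1}. \tag{2.4}
$$
For $w\approx1/\lambda$ the same bound holds by hypothesis.

Let $m$ be the Fourier transform of the piece of the measure that comes from $\Omega_w$. Squaring the bound in Lemma 2.1, we obtain for $1\le t\le2$
$$
|m(\delta_t\xi)|^2\lesssim\big|\{(z,\tilde z)\in\Omega_w^2:\ |\xi'\cdot(y-\tilde y)+t^{b-a}\xi_d(P(y)-P(\tilde y))|\le1\}\big| .
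$$
The same bound holds for $\lambda^{-2}|\partial_tm(\delta_t\xi)|^2$. Because $a\ne b$, a fixed pair $(z,\tilde z)$ satisfies this condition only for a set of $t$ of measure $O((1+\lambda|P(y)-P(\tilde y)|)^{-1})$. By (2.3) and (2.4), the square of the $L^2$ norm of the maximal operator for this piece is at most a constant times
$$
\iint_{\Omega_w^2}\frac{\lambda\,dz\,d\tilde z}{1+\lambda|P(y)-P(\tilde y)|}\lesssim w^{2/p_0-1}\log\lambda .
$$
Its $L^\infty$ norm is $O(w^{1/p_0})$. By interpolation its $L^{p_0}$ norm is $\lessapprox1$, and we sum over $w$. ∎

The next lemma adapts the use of Łojasiewicz's inequality in [LLOO].

**Lemma 2.3.** *If $S$ is analytic and $\Pi$ is not drifting, then $M_2(\lambda)\lessapprox1$ for $\eta$ supported near $x_0$.*

*Proof.* Let $\omega$ be the unit normal at $x_0$. Write $S=\{x_0+y+\phi(y)\omega:y\in\omega^\perp\}$ and $\zeta=\zeta'+\zeta_\omega\omega$. We may assume $|\zeta_\omega|\approx\lambda$. With $\Psi=\zeta'\cdot y+\zeta_\omega\phi$ and $R=1+|\zeta'|$, we claim that for smooth $\chi$ of small support
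$$
\Big|\int e^{-i\Psi}\chi\,dy\Big|\lessapprox R^{-1/2},\qquad\Big|\int e^{-i\Psi}\zeta_\omega\phi\,\chi\,dy\Big|\lessapprox R^{1/2}. \tag{2.5}
$$

Łojasiewicz's gradient inequality gives $|\phi|\lesssim|\nabla\phi|\lesssim|\nabla^2\phi|$ near $0$. On the set where $1+\lambda|\nabla\phi|\approx r$ we therefore have $|\zeta_\omega\phi|\lesssim r$. If $r\not\approx R$, then $|\nabla\Psi|\gtrsim r+R$ there. If $r\approx R\gg1$, then $|\nabla^2\Psi|\gtrsim R$. The case $r\approx R\approx1$ is trivial.

Split each such set according to which of finitely many directional derivatives is large, and apply van der Corput's lemma along lines in that direction. All sets involved are subanalytic, so the number of intervals of monotonicity is uniformly bounded. Summing over dyadic $r$ proves (2.5).

Suppose first that $\omega$ is not an eigenvector. Let $\omega_1\ne0$ be the component of $A\omega$ in $\omega^\perp$. Wherever $|(\delta_t\xi)'|\ll\lambda$, we have $|\partial_t(\delta_t\xi\cdot\omega_1)|\approx\lambda$. Thus
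$$
\int_1^2\frac{\lambda\,dt}{1+|(\delta_t\xi)'|}\lesssim\log\lambda,
$$
and we apply (2.3) with $R=\lambda$.

Otherwise $A\omega=b\omega$ and $x_0\cdot\omega=0$. Then $|(\delta_t\xi)'|\approx|\xi'|$, and $A\zeta\cdot z=A\zeta'\cdot(x_0+y)+b\zeta_\omega\phi$ for $z\in S$. By (2.5),
$$
|\widehat\sigma(\delta_t\xi)|\lessapprox R^{-1/2},\qquad|\partial_t\widehat\sigma(\delta_t\xi)|\lessapprox R^{1/2}.
$$
Apply (2.3) on each dyadic region $1+|\xi'|\approx R$. ∎

For the power gain, and again in Section 3, we need cone decoupling in the following form. It is the theorem of Bourgain–Demeter [BD] when $n=3$. The case $n=4$ follows by the iteration of Pramanik–Seeger [PS]; see [BGHS, Section 7].

**(D)** *Identify frequency space with an $n$-dimensional space of functions $P$ on $[1,2]$, where $n\in\{3,4\}$, using a basis that is bounded in $C^\infty$ and whose Wronskian has modulus $\gtrsim1$. Let the points $x_J$ be $\ell$-separated, and let $\widehat{F_J}$ be supported where*
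$$
\|P\|\lesssim1,\quad|P(x_J)|\lesssim\ell^2,\quad|P'(x_J)|\lesssim\ell,\quad|P''(x_J)|\approx1 .
$$
*Then for $q\ge2$,*
$$
\Big\|\sum F_J\Big\|_q\lesssim_\epsilon\ell^{-\epsilon-(1/2-3/q)_+}\Big(\sum\|F_J\|_q^2\Big)^{1/2}.
$$
*The same holds for the preimages of these sets under any linear map.*

**Lemma 2.4.** *Under the hypotheses of Theorem 1.1 or Theorem 1.2, there are $p_1<\infty$ and $c>0$ with $M_{p_1}(\lambda)\lesssim\lambda^{-c}$.*

*Proof. Step 1: a curvature function.* Consider a slice $x_2=\varphi(x_1)$ of $S$ parallel to a coordinate plane. Where $\varphi''\ne0$, write its tangent lines as $vx_1+x_2=L(v)$, and put $Q=a_2L+(a_1-a_2)vL'$. Direct calculation gives
$$
Q''=(2a_1-a_2)L''+(a_1-a_2)vL'''=\frac{\mathcal C}{(\varphi'')^3},\qquad
\mathcal C=(a_2-2a_1)(\varphi'')^2-(a_2-a_1)\varphi'\varphi'''.
$$
We claim that there is a smooth function $\mathcal D$ on $S$, vanishing to at most finite order at the base point, of one of two kinds:

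- a principal $2\times2$ minor of the Hessian of a graphing function;
- the function $n_2^N\varphi''\mathcal C$ for some coordinate plane. Here $n_2$ is the second component of the normal, and $N$ is large enough to clear denominators.

In the setting of Theorem 1.1, rotate $x'$ so that $\Phi(se_1)-\Phi(0)\sim Cs^m$ with $C\ne0$. Then $\mathcal C\sim C^2m^2(m-1)(b-ma)s^{2m-4}$, which proves the claim.

Now let $S$ be analytic and not a hyperplane, and suppose that all these functions vanish identically. We show that $S$ is exceptional. On an open set the Gauss map has rank one, so $S$ is the envelope of a family of hyperplanes $\sum_kN_k(s)x_k=N_0(s)$.

Let $N_i,N_j$ be linearly independent, with $i,j\ge1$. After shrinking, $s$ and the variables $x_k$, $k\ne i,j$, are coordinates on $S$. For the $(i,j)$ slices we have
$$
v=N_i/N_j,\qquad L=\Big(N_0-\sum_{k\ne i,j}x_kN_k\Big)\Big/N_j,\qquad L''\ne0.
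$$
The equation $Q''=0$ forces $a_i\ne a_j$ and $L\in\operatorname{span}(1,v,|v|^\nu)$, where $\nu=a_j/(a_j-a_i)\notin[0,1]$. Hence, for every independent pair,
$$
\operatorname{span}(N_0,\dots,N_d)=\operatorname{span}\big(N_i,\,N_j,\,|N_i|^\nu|N_j|^{1-\nu}\big). \tag{2.6}
$$
This space defines a projective plane curve. The curve is invariant under a group that is diagonal in the displayed basis, with weights $1,0,\nu$.

Suppose that three of $N_1,\dots,N_d$ are pairwise independent. If the curve is a conic, then $\nu\in\{-1,2\}$ for all three pairs. All three ratios $a_i/a_j$ then lie in $\{2,1/2\}$, which is impossible.

If the curve is not a conic, its projective symmetry group is one-dimensional, by the classical result of Klein and Lie. The three bases then coincide up to order and scalars. Since $\nu\notin[0,1]$ for each pair, none of the three weights lies between the other two. This is also impossible.

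Thus the nonzero $N_k$, $k\ge1$, form two proportionality classes. By (2.6), the exponents $a_k$ take a single value, $\alpha$ or $\beta$, on each class. So $S$ is the envelope of $vl_1(x)+l_2(x)=c_1v+c_2+C|v|^\nu$, which is an exceptional cylinder. The claim follows.

*Step 2: reduction to small balls.* Let $\kappa=\lambda^{-\epsilon_0}$ with $\epsilon_0>0$ small. Below, $C$ does not depend on $\epsilon_0$. The part of $\sigma$ where $|\mathcal D|\lesssim\kappa$ has mass $O(\kappa^c)$. It contributes $O(\lambda^{1/p}\kappa^c)$ to $M_p(\lambda)$, which is a negative power of $\lambda$ when $p$ is large.

Cut the rest smoothly into balls of radius $\kappa^C$. It suffices to bound the contribution of each ball by $\kappa^{-C}\lambda^{-1/40}$ on $L^2$ or on $L^6$. We may then sum over the balls and interpolate with $L^\infty$.

If $\mathcal D$ is of the first kind, stationary phase gives Fourier decay $\kappa^{-C}\lambda^{-1}$, and (2.3) applies.

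*Step 3: the second kind.* Non-stationary phase lets us assume $|\xi_2|\ge\kappa^C\lambda$. Translations depending on $t$ preserve $L^6(dx\,dt)$. So, by Minkowski's inequality and (2.2), it suffices to prove for each plane slice that
$$
\|\mathcal A_tf\|_{L^6(\mathbb R^2\times I)}\lesssim\kappa^{-C}\lambda^{-1/6-1/40}|I|^{1/6}\|f\|_6 \tag{2.7}
$$
on intervals $I$ of length $\lambda^{-1/2}$.

After a dilation, $I$ is centered at $t=1$. By stationary phase, the multiplier has size $O(\kappa^{-C}\lambda^{-1/2})$ and phase
$$
\xi_2L(\xi_1/\xi_2)+(t-1)\xi_2Q(\xi_1/\xi_2)+O(\kappa^{-C}).
$$
After a smooth cutoff to $I$, the space-time Fourier transform is negligible outside the $\lambda^{2/3}$-neighborhood of a cone. The curvature of this cone is at least $\kappa^C$, since $|Q''|\ge\kappa^C$.

Split $f=\sum f_J$ into sectors of angle $1/R$, where $R=\lambda^{1/10}$. Each $f_J$ interacts only with an arc of length $\kappa^{-C}/R$. Interpolation between $L^2$ and $L^\infty$ gives
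$$
\|\mathcal A_tf_J\|_6\lesssim\kappa^{-C}\lambda^{-1/6}R^{-2/3}\|f_J\|_6 .
$$
Divide the cone into $\kappa^{-C}$ parts and normalize each by a linear map. By (D) and Hölder's inequality, summing in $\ell^6$ costs $\kappa^{-C}R^{1/3+\epsilon}$. Since $\sum\|f_J\|_6^6\lesssim\|f\|_6^6$, we obtain (2.7). ∎

The remaining ingredient is the following estimate, which is proved in Section 3.

**Theorem 2.5.** *Let $(p,q)$ and $\phi$ be as in Theorem 1.5(a), and let $\sigma$ have any smooth density of sufficiently small support. For isotropic dilations,*
$$
\|\mathcal A_tP_\lambda f\|_{L^q(\mathbb R^3\times[1,2])}\lessapprox\lambda^{-1/q}\|f\|_p. \tag{2.8}
$$
*If $q=p$, then also*
$$
\|\sigma*P_\lambda f\|_p\lessapprox\lambda^{-1/p}\|f\|_p. \tag{2.9}
$$

*Proof of (b)⇔(c)⇒(a) in Theorem 1.1.* Lemmas 2.2 and 2.4 show that (c) implies (a). The bound
$$
\sigma(\{|x_d-v|\le r\})\lesssim r\int_{|\lambda|\le1/r}|\widehat\sigma(0,\lambda)|\,d\lambda
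$$
shows that (b) implies (c). The converse follows from Lemma 2.1, after the Taylor approximation used in Lemma 2.2. ∎

*Proof of sufficiency in Theorem 1.2.* By Lemma 2.4, we need only the first estimate in (2.1). For (a), this is Lemma 2.3. For (b), fix $p_0$ with $\max(2,h)<p_0<p$.

In the case of two exponents, (1.3) implies $|\widehat\sigma(\lambda\omega)|\lesssim|\lambda|^{-1/p_0}$; see [AGV, Chapter 7]. As above, this gives the hypothesis of Lemma 2.2.

If $d=3$, apply (2.9) with exponent $p_0$. After a linear change of variables, it bounds $\mathcal A_tP_\lambda$ and $\lambda^{-1}\partial_t\mathcal A_tP_\lambda$ at each fixed $t$, whatever the dilations are. Now use (2.2). ∎

*Proof of Theorem 1.5(a).* The proof of Theorem 2.5 uses only finitely many pairs $l_1,l_2$. By resolution of singularities, the integrability of $W$ for these pairs is an open condition on the exponents. So (2.8) and (2.2) give $\|\mathcal M_{\rm loc}P_\lambda\|_{L^{\tilde p}\to L^{\tilde q}}\lessapprox1$ for $(\tilde p,\tilde q)$ near $(p,q)$ with $\tilde q\ge\tilde p$. Interpolation with Lemma 2.4 gives a negative power of $\lambda$ at $(p,q)$. The low frequencies are handled by Young's inequality. ∎

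## 3 Proof of Theorem 2.5

Put
$$
\Delta=\frac1p-\frac1q,\qquad H=p(1-\Delta).
$$
Condition (1.2) says that $0\le\Delta<1/q$ and $H>2$. In particular $p>2$ and $\Delta<1/5$.

Translating $\sigma$ does not change the norms in question, so we take $x_0=0$. We may assume $|\xi_3|\approx\lambda$. Let $k$ be the order of $\phi$ at $0$, and choose linear coordinates with $\partial_2^k\phi(0)\ne0$. By symmetry we consider only $s=y_1>0$.

### 3.1 Decomposition into cells

By the Weierstrass and Puiseux theorems,
$$
\partial_2^2\phi=U(y)\prod_{i=1}^{k-2}(y_2-r_i(s)),\qquad U(0)\ne0,
$$
and $\partial_2\phi$ has a similar factorization. All the roots are $O(s)$. Let $g$ range over the distinct real parts of the roots of both functions.

Fix a bump function $\chi\geq 0$ that equals $1$ on $[-1,1]$. Normalizing the functions
$$
\prod_{\tilde g\ne g}\chi\Big(\frac{y_2-g(s)}{y_2-\tilde g(s)}\Big)
$$
gives a partition of unity. On the part belonging to $g$, put $\tau=y_2-g(s)$ and decompose smoothly into *cells* $s\approx\rho$, $|\tau|\approx u$. The cutoffs have bounded derivatives with respect to $\rho\partial_s$ and $u\partial_\tau$.

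The region where $s$ or $|\tau|$ is below $1/\lambda$ has mass $O(1/\lambda)$. Its $L^1\to L^\infty$ norm is $O(\lambda)$, so its $L^p\to L^q$ norm is $O(\lambda^{2\Delta-1})=O(\lambda^{-1/q})$. This leaves $O(\log^2\lambda)$ cells, and we fix one.

On this cell, $|y_2-r(s)|\approx u+|g(\rho)-r(\rho)|$ for every root $r$. Put
$$
d_i=|g(\rho)-r_i(\rho)|,\qquad E(v)=v^2\prod_i(v+d_i),\qquad E=E(u),\qquad e=E+\lambda^{-1}.
$$
Taylor's formula gives
$$
\phi(s,g(s)+\tau)=\phi_0(s)+\phi_1(s)\tau+\phi_2(s,\tau),\qquad|(\rho\partial_s)^i(u\partial_\tau)^j\phi_2|\lesssim E. \tag{3.1}
$$
Here $\phi_0$ and $\phi_1$ are Puiseux series, with $\phi_0=O(s^k)$ and $\phi_1=O(s^{k-1})$. Write $g(s)=\alpha s+o(s)$, and set
$$
G=|g(\rho)-\alpha\rho|,\qquad B=|\phi_0(\rho)|,\qquad V=u|\phi_1(\rho)|+E.
$$
The two factorizations show that, on the cell,
$$
u^2|\partial_2^2\phi|\approx E,\qquad u|\partial_2\phi|\approx V. \tag{3.2}
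$$

Let $u_0$ be the least $v\ge u$ with $E(v)\ge B+|\phi_1(\rho)|v$. Then $u_0\lesssim u+\rho$. Put $w=E(u_0)$ and $\theta=u/u_0$.

On the strip $s\approx\rho$, $|\tau|\le u_0$, we have $|\phi|\lesssim w$. Apply the hypothesis there with $l_1=y_1$ and $l_2=y_2-\alpha y_1$. Together with the definition of $u_0$, this gives
$$
w\approx B+V/\theta,\qquad\rho u_0\lesssim w^{1/p}\big(\rho(G+u_0)\big)^\Delta. \tag{3.3}
$$

The small constant $c_0$ in the next lemma is fixed in subsection 3.3.

**Lemma 3.1.** *We have $E\ge\theta^{2H}w$. If $G\ge c_0u_0$, then $E\gtrsim\theta^{3H/2}w$ and $B\lesssim G^2$.*

*Proof.* Integrability of $W$ on small balls gives $k\le2H$, and clearly $E\ge\theta^kw$.

Now let $G\ge c_0u_0$. Then $B\le w\lesssim u_0^2\lesssim G^2$. Put $n=2+\#\{i:d_i\le c_1u_0\}$, where $c_1\ll c_0$. We have $E\gtrsim\theta^nw$ and $w\lesssim u_0^n$, so it suffices to show that $n\le3H/2$. Write $G\approx\rho^j$ with $j>1$.

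If $j\ge2$, then $\rho\gtrsim G^{1/2}$, and (3.3) gives
$$
u_0^{n/p}\gtrsim u_0G^{(1-3\Delta)/2}\gtrsim u_0^{3(1-\Delta)/2}.
$$
Hence $n\le3H/2$, provided the support of $\sigma$ is small.

If $1<j<2$, the $n-2$ roots in question agree with $g$ up to and including the term in $s^j$. Continuing them once around $s=0$ multiplies that term by $e^{2\pi ij}\ne1$, and so produces $n-2$ further roots. Thus $2(n-2)\le k-2$, and $n\le H+1<3H/2$. ∎

### 3.2 Estimates for arcs

An *arc of length $\ell$* is a smooth piece of the cell on which $s$ lies within $\ell\rho$ of a point $s_J$. Let $N(\ell)$ be $\lambda^{1/q}$ times the largest $L^p\to L^q(dx\,dt)$ norm of the averaging operator over such an arc. The operator is restricted to the frequencies under discussion, and $t$ ranges over a fixed compact interval in $(0,\infty)$. For (2.9) we use the norm at $t=1$ instead. We must show that $N(1)\lessapprox1$.

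Put
$$
\psi(s)=\xi_1s+\xi_2g(s)+\xi_3\phi_0(s),\qquad\Theta=\rho^2|\psi''(s)|+\rho^3|\psi'''(s)|.
$$
The span of $g''$ and $\phi_0''$ has a basis with distinct leading exponents. Hence $\Theta$ has constant size for $s\approx\rho$, and it controls $\rho^i|\psi^{(i)}|$ for all $i\ge2$. When $G\ge c_0u_0$, Lemma 3.1 shows that $g''$ and $\phi_0''$ themselves have distinct leading exponents, unless $\phi_0=0$. So in that case
$$
\Theta\approx|\xi_2|G+\lambda B. \tag{3.4}
$$

Integrate by parts in $\tau$ and in $s$, using (3.1). The Fourier transform of an arc is negligible unless both
$$
u|\xi_2+\xi_3\phi_1(s_J)|\lesssim\lambda(\lambda^\epsilon e+\ell V) \tag{3.5}
$$
and
$$
\rho|\psi'(s_J)|\lesssim\ell\rho^2|\psi''(s_J)|+\ell^2\Theta+\lambda^\epsilon(\lambda V+\ell^{-1}). \tag{3.6}
$$
These conditions are stable under $\xi\mapsto t\xi$ for $t\approx1$. They compare the sizes of finitely many linear forms in $\xi$. By dyadic decomposition, the corresponding smooth cutoffs therefore have kernels with $L^1$ norm $\lessapprox1$.

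When $G\ne0$, define
$$
K(\ell)=\ell\rho u\,e^{-1/p}(\ell^3\rho G)^{-\Delta}.
$$

**Lemma 3.2.**

*(a) $N(\ell)\lessapprox(\ell\rho u)^{1-\Delta}e^{-1/p}$.*

*(b) If $G\ne0$ and the frequencies satisfy $|\xi_2+c\xi_3|\lessapprox1/u$ for some fixed $c$, then $N(\ell)\lessapprox K(\ell)$.*

*(c) For $\ell\le\ell'$ we have $N(\ell')\lessapprox(\ell'/\ell)^{1-1/p-1/q}N(\ell)$ under any one of the following conditions:*

- *(c1) $\ell\gtrsim e/V$;*
- *(c2) $\Theta\ell^2\gtrsim\lambda V+\ell^{-1}$;*
- *(c3) $\rho^2|\psi''|\approx\Theta_0$ on the longer arc, and $\Theta_0\ell\gtrsim\Theta\ell^2+\lambda V+\ell^{-1}$.*

*(d) If $G\ge c_0u_0$ and $\Theta\ell^2\gtrsim\lambda V+\lambda e/\ell$, then for the space-time norm*
$$
N(1)\lessapprox\ell^{-(1/2-1/p)-(1/2-3/q)_+}N(\ell).
$$

*Proof.* (a) We use the sharp local smoothing theorem in the plane [GWZ, GLMX]. For a curve with non-vanishing curvature and frequencies $\gtrsim\Lambda\ge1$, it says that the averaging operator maps $L^r$ to $L^r(dx\,dt)$ with norm $O(\Lambda^{\epsilon-\min(1/2,2/r)})$ for $r\ge2$. The bound is uniform under smooth perturbations of the curve.

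For fixed $s$, the slice of the arc is an affine image of such a curve, by (3.1) and (3.2). Its rescaled frequency is $\gtrsim\lambda E$. The arc therefore has $L^r$ norm
$$
\lessapprox\ell\rho u\,(\lambda e)^{-\min(1/2,2/r)}.
$$
Its $L^1\to L^\infty$ norm is $O(\lambda)$. Interpolation with $r=q(1-\Delta)$ gives
$$
N(\ell)\lessapprox\lambda^{1/p}(\ell\rho u)^{1-\Delta}(\lambda e)^{-\min((1-\Delta)/2,\,2/q)}.
$$
The minimum exceeds $1/p$ by (1.2), which proves (a). At a fixed time with $q=p$, interpolate instead between the $L^2$ bound $\ell\rho u(\lambda e)^{-1/2}$ and the $L^\infty$ bound $\ell\rho u$.

(b) Integrate by parts in $\tau$ and use (3.2). For each $s$, we may restrict $\tau$ to the set where $\lambda u|\partial_2\phi-c|\lessapprox(\lambda e)^{1/2}$. This set has measure $\lessapprox u(\lambda e)^{-1/2}$.

Let $F(x')$ be the convolution in $x_2$ of $\|f(x',\cdot)\|_p$ with $u^{-1}(1+|x_2|/u)^{-2}$. Then $\|F\|_p\lesssim\|f\|_p$, and $F$ is essentially constant at scale $u$ in $x_2$. The frequency localization and Young's inequality give $\|f(x',\cdot)\|_q\lessapprox\lambda^\Delta F(x')$. Hence, up to a negligible term,
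$$
\|\mathcal A_tf(x',\cdot)\|_q\lessapprox\lambda^\Delta u(\lambda e)^{-1/2}\int_{|s-s_J|\le\ell\rho}F\big(x'-t(s,g(s))\big)\,ds .
$$
The last curve is an affine image, with determinant $\approx\ell^3\rho G$, of a curve with curvature $\approx1$. Convolution with such a curve maps $L^{3/2}$ to $L^3$ [Lit], and hence maps $L^p$ to $L^q$ in our range. Since $p>2$, (b) follows.

(c) Suppose that the frequency sets (3.5)–(3.6) of the shorter arcs have overlap $\lessapprox1$. Let $f_J$ be the localized inputs and $F_J$ the outputs. Interpolation with Plancherel's theorem gives
$$
\Big\|\sum F_J\Big\|_q\lessapprox\Big(\sum\|F_J\|_q^{q'}\Big)^{1/q'},\qquad\Big(\sum\|f_J\|_p^p\Big)^{1/p}\lessapprox\|f\|_p. \tag{3.7}
$$
The assertion then follows from Hölder's inequality. It remains to check the overlap.

In case (c1) we may assume $V\gg e$. Then $u\rho|\phi_1'|\approx V$, and (3.5) confines $s_J$ to an interval of length $\lessapprox\ell\rho$. In case (c3), the same conclusion follows from (3.6).

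In case (c2), let $Z(x)=\rho\psi'(\rho x)/\Theta$. Then $|Z'|+|Z''|\approx1$ and $|Z'''|\lesssim1$, while (3.6) implies $|Z|\lesssim\ell|Z'|+\lambda^\epsilon\ell^2$. Each dyadic size of $\ell+|Z'|$ accounts for $O(\lambda^\epsilon)$ arcs.

(d) By (3.4) and a dyadic decomposition in $\xi_2$, we may fix the size of $\Theta$. Insert a smooth cutoff in $t$. Let $\zeta$ be the frequency dual to $t$, and put
$$
P(x)=\frac{\zeta+\psi(\rho x)}{\Theta},\qquad x_J=s_J/\rho .
$$
The space-time Fourier transform of the output of an arc is negligible unless $|\zeta+\xi\cdot z|\le\lambda^\epsilon$ for some $z$ on the arc. Combine this with (3.1), (3.5), (3.6) and the hypothesis. With $\tilde\ell=\lambda^\epsilon\ell$, which we may assume is at most $1$, we get
$$
|P(x_J)|\lesssim\tilde\ell^2|P''(x_J)|+\tilde\ell^3,\qquad|P'(x_J)|\lesssim\tilde\ell\,|P''(x_J)|+\tilde\ell^2,\qquad|P''|+|P'''|\approx1 .
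$$

The function $P$ lies in the span of
$$
1,\qquad x,\qquad \frac{g(\rho x)-\alpha\rho x}{G},\qquad\frac{\phi_0(\rho x)}{B},
$$
where the last function is omitted if $\phi_0=0$. As $\rho\to0$, these converge up to sign to distinct powers of $x$. So their Wronskian has modulus $\approx1$.

Decompose each output dyadically according to $\tilde\ell+|P''(x_J)|\approx\kappa$. If $\kappa\approx1$, then (D) applies directly.

If $\kappa\ll1$, then $|P'''|\approx1$. Group the arcs into intervals of length $\kappa$. On such an interval $|P'|\lesssim\kappa^2$ and $|P''|\lesssim\kappa$, so (D) applied to the derivatives $P'$ decouples the groups. Within a group, rescale $x$ by $\kappa$ and divide $P$ by $\kappa^3$. Then (D) applies again, with parameter $\tilde\ell/\kappa$.

Altogether we have $\ell^2$ decoupling into arcs with constant $\lessapprox\ell^{-(1/2-3/q)_+}$. Condition (c2) holds, so Hölder's inequality and the second bound in (3.7) finish the proof. ∎

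### 3.3 Completion of the proof

**Case 1: $G<c_0u_0$.** Let $T=\theta^Hw$. By (3.3), $(\rho u)^H\lesssim T$. If $e\ge\lambda^{-\epsilon}T$, then Lemma 3.2(a) gives $N(1)\lessapprox1$.

Otherwise let $\ell=e/T$. If Lemma 3.2(c) applies with $\ell'=1$, then, since $2/q>1/p$,
$$
N(1)\lessapprox(\rho u)^{1-\Delta}e^{-1/p}\ell^{2/q}\lesssim(T\ell/e)^{1/p}=1 .
$$

If $V\gtrsim T$, condition (c1) holds. If $V\ll T$, then $w\approx B$ by (3.3), and (3.5) gives $|\xi_2|\lesssim\lambda w/u_0$. Choosing $c_0$ small, we obtain $|\xi_2|G\ll\lambda B$, so $\rho^2|\psi''|\approx\Theta\approx\lambda w$. By Lemma 3.1, $\ell\ge\theta^H$. Therefore $w\ell\ge T\ge V$ and $\lambda w\ell^2\ge\lambda e\ge1$, which is condition (c3).

**Case 2: $G\ge c_0u_0$.** Put $\mathcal R(\ell)=N(\ell)/K(\ell)$. By (3.3),
$$
K(1)\lesssim\theta\,(w/e)^{1/p}. \tag{3.8}
$$
Parts (a) and (c) of Lemma 3.2 become
$$
\mathcal R(\ell)\lessapprox(\ell^2G/u)^\Delta,\qquad\mathcal R(\ell')\lessapprox(\ell/\ell')^{2/q-2\Delta}\,\mathcal R(\ell). \tag{3.9}
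$$
Note that $2/q-2\Delta>0$.

We first reduce to the situation where
$$
e\lesssim w,\qquad\Theta\gtrsim\lambda w. \tag{3.10}
$$

Suppose that $\lambda V\le\lambda^\epsilon$. Then (3.5) gives $|\xi_2|\lessapprox1/u$, so $\mathcal R(\ell)\lessapprox1$ for all $\ell$ by Lemma 3.2(b). If $w\lessapprox e/\theta$, then (3.8) finishes the proof. Otherwise $w\approx B$, and (3.10) follows from (3.4).

Suppose instead that $\lambda V>\lambda^\epsilon$. Then $e\lesssim V\lesssim w$. By (3.2) and integration by parts in $\tau$, we may assume $|\xi_2|\approx\lambda V/u$. Thus
$$
\Theta\approx\lambda(B+GV/u)\gtrsim\lambda w, \tag{3.11}
$$
and (3.10) holds again.

Now put
$$
\ell_2\approx(e/w)^{1/3}+(V/w)^{1/2}\lesssim1,\qquad X=\ell_2^3\,w/e\gtrsim1,\qquad\ell_1=\min(\ell_2,e/V).
$$
If $X\gg1$, then $\ell_2^2\approx V/w$ and $\ell_1=e/V$. In every case $\ell_1\approx\ell_2/X$. We claim that
$$
\mathcal R(\ell_2)\lessapprox X^{\Delta-2/q}. \tag{3.12}
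$$

If $\lambda V\le\lambda^\epsilon$, then $X\lessapprox1$ and (3.12) is already known. So assume $\lambda V>\lambda^\epsilon$. By (c1) and (3.9), it suffices to show that $\mathcal R(\ell_1)\lessapprox X^{-\Delta}$. There are three possibilities.

*(i) $GV/u\gg B$.* Here $\rho^2|\psi''|\approx\Theta\approx\lambda GV/u$. Let $\ell_0=(eu/(VG))^{1/2}$. If $\ell_0<\ell_1$, then
$$
\Theta\ell_0\approx\lambda e/\ell_0\gtrsim\lambda V+\ell_0^{-1},
$$
so (c3) holds at length $\ell_0$. Apply (3.9) at length $\min(\ell_0,\ell_1)$. This gives $\mathcal R(\ell_1)\lessapprox(e/V)^\Delta\lesssim X^{-\Delta}$.

*(ii) $GV/u\lesssim B$ and $X\gg1$.* Here $\ell_1^2G/u\lesssim\ell_1^2w/V\approx X^{-2}$, and the first bound in (3.9) suffices.

*(iii) $GV/u\lesssim B$ and $X\approx1$.* Here $\Theta\approx\lambda w$ and $\ell_1\approx\ell_2$. Let $\ell_0=(u/G)^{1/2}$, so that $\ell_0^2\gtrsim V/w$. By (3.9), $\mathcal R(\ell)\lessapprox1$ for $\ell\le\ell_0$, so we may assume $\ell_0<\ell_1$.

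Condition (c2) holds at the length
$$
\ell_*=\max\big(\ell_0,(\lambda w)^{-1/3}\big)\lesssim\ell_1 .
$$
It remains to show that $\mathcal R(\ell_*)\lessapprox1$ when $\ell_*=(\lambda w)^{-1/3}>\ell_0$. On an arc of this length, $\rho^2\psi''$ varies by $O(\Theta\ell_*)=O(\ell_0^{-2})$. Split the frequencies smoothly into two parts.

- Where $\rho^2|\psi''(s_J)|\lesssim\ell_0^{-2}=G/u$, Lemma 3.2(b) applies with $c=\phi_0''(s_J)/g''(s_J)$.
- Where $\rho^2|\psi''(s_J)|\gg\ell_0^{-2}$, condition (c3) holds at length $\ell_0$. Indeed, $\lambda V+\Theta\ell_0^2\lesssim\lambda w\ell_0^2\le\ell_0^{-1}$.

This proves (3.12).

By (3.10), Lemma 3.2(d) applies at length $\ell_2$. It gives $\mathcal R(1)\lessapprox\ell_2^\beta\,\mathcal R(\ell_2)$ with
$$
\beta=\min\Big(\frac12+\frac1q,\ \frac4q\Big)-2\Delta .
$$
For the fixed-time estimate we use (c2) instead, which gives the same inequality with $\beta=2/q$. In both cases $\beta/3+\Delta-2/q\le0$. Since $\ell_2^3=Xe/w$, (3.8) and (3.12) yield
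$$
N(1)\lessapprox\theta\,(w/e)^\vartheta,\qquad\vartheta=\frac1p-\frac\beta3 .
$$

By Lemma 3.1, $1\lesssim w/e\lesssim\theta^{-3H/2}$. So it suffices to check that $3H\vartheta\le2$.

- At a fixed time, $3H\vartheta=1$.
- For the space-time norm with $q\ge6$, we have $3\vartheta=5/p-6/q\le2/p$ and $H\le p$.
- For the space-time norm with $q\le6$, we have $3H\vartheta=(1-\Delta)\big(2+p(3\Delta-\tfrac12)\big)$. This is at most $2$ when $\Delta\le1/6$. When $1/6<\Delta<1/5$, the bound $p<1/(2\Delta)$ shows that it is at most $\frac56\cdot\frac94<2$.

This completes the proof of Theorem 2.5. ∎

## 4 Necessary conditions

The examples below are of the standard kind used in [IS1] and [Sch].

*Proof of (a)⇒(c) in Theorem 1.1.* We may assume that $r$ is small and that $v$ is near $\Phi(0)\ne0$. Let $f$ be the indicator function of $\{|x'|\le C,\ |x_d|\le Cr\}$. If $|x'|\le1$ and $x_d=t^bv$ for some $t\in[1,2]$, then
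$$
\mathcal Mf(x)\ge\sigma(\{|z_d-v|\le r\}).
$$
These points $x$ fill a set of measure $\approx1$, while $\|f\|_p\approx r^{1/p}$. ∎

*Proof of necessity in Theorem 1.2(b).* Let $\Pi=\{\omega\cdot x=c\}$, where $A\omega=b\omega$ and $c\ne0$. Put
$$
F(r)=|r|^{-1/p}\,\big|\log|r|\big|^{-1}\,1_{\{|r|\le1/2\}},\qquad f(x)=F(\omega\cdot x)\,1_{\{|x|\le C\}}.
$$
Then $f\in L^p$. If $|x|\le C/2$ and $\omega\cdot x=t^bc$ for some $t\in[1,2]$, then
$$
\mathcal A_tf(x)=\int F\big(t^b(c-\omega\cdot z)\big)\,d\sigma(z).
$$
By (1.3), this integral diverges when $p\le h$. Thus $\mathcal Mf=\infty$ on a set of positive measure. ∎

*Proof of Theorem 1.5(b).* For small $r_1,r_2,w$, let
$$
\mathcal B=\{|l_1(x')|\le r_1,\ |l_2(x')|\le r_2,\ |x_3|\le w\},\qquad f=1_{3\mathcal B}.
$$
Then $\mathcal M_{\rm loc}f\ge\sigma(x_0+\mathcal B)$ on $\bigcup_{1\le t\le2}(tx_0+\mathcal B)$. Since $0\notin\Pi$, the third coordinate of $x_0$ is nonzero, so this union has measure $\gtrsim r_1r_2$. Boundedness from $L^p$ to $L^q$ therefore implies
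$$
\big|\{|l_1|\le r_1,\ |l_2|\le r_2,\ |\phi|\le w\}\big|\lesssim(r_1r_2)^{1/p-1/q}\,w^{1/p}.
$$
Summing over dyadic $r_1,r_2,w$ shows that $W^\kappa$ is integrable near $0$ for $0<\kappa<1$. If $p=q$, keep $r_1,r_2$ fixed and sum over $w$ alone. ∎
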